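\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Elliptic curves of every rank in characteristic two]{Elliptic curves of every rank over global function fields of characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rational points of an elliptic curve over a global field form a finitely generated group. Over a function field its rank can be arbitrarily large, but this does not tell us which integers occur as ranks. We settle this question in characteristic two: for every global function field $K$ of characteristic $2$ and every $r\ge0$, infinitely many non-isotrivial elliptic curves over $K$ have algebraic and analytic rank exactly $r$.
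\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $K$ be a global field and $E$ an elliptic curve over $K$. By the theorem of Mordell and Weil, the group $E(K)$ is finitely generated. One can therefore fix $K$, let $E$ vary, and ask which integers occur as the rank of $E(K)$, and which occur infinitely often. To show that $r$ occurs one has to produce $r$ independent points and also prove that there are no more.

Over number fields the published results concern small $r$. Mazur and Rubin \cite{MR} treat rank $0$ over every number field, and Koymans and Pagano \cite{KP} and Zywina \cite{Zy1} treat rank $1$. In \cite{Zy2} Zywina obtains each $r\le4$ infinitely often over every number field, and Savoie \cite{Sa} obtains rank $6$ over $\mathbb Q(i)$. The corresponding question for analytic ranks is studied by Naccarato \cite{Na}.

Over function fields ranks are unbounded. Tate and Shafarevich \cite{TS} showed this with isotrivial curves, and Elkies \cite{El} gave isotrivial examples in characteristic $2$. Ulmer \cite{Ul} constructed non-isotrivial curves of arbitrarily large rank over $\F_p(t)$ for every $p$, and Pries and Ulmer \cite{PU} found others in Artin--Schreier extensions. These constructions give exact formulas for the rank over a rational function field, where the elliptic surfaces involved are dominated by products of curves. After base change to a given field $K$ of arbitrary genus they give only lower bounds. The upper bounds in \cite{MR,KP,Zy1,Zy2}, on the other hand, come from a form of $2$-descent which requires $2$ to be invertible.

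We determine the set of ranks for every global field of characteristic $2$.

\begin{thm}\label{main}
Let $K$ be a global function field of characteristic $2$, and let $r\ge0$. There are infinitely many elliptic curves $E$ over $K$, with distinct nonconstant $j$-invariants, such that
$$\rank E(K)=\ord_{s=1}L(E/K,s)=r.$$
\end{thm}

There is no restriction on the genus, the class number or the constant field of $K$. The statement about algebraic ranks extends to higher transcendence degree.

\begin{cor}\label{fg}
Over an infinite finitely generated field of characteristic $2$, every $r\ge0$ is the rank of infinitely many elliptic curves with distinct $j$-invariants.
\end{cor}

We obtain the $r$ points one at a time, from a tower
$$F=F_0\subset F_1\subset\dots\subset F_r\subset K$$
in which the $F_i$ are rational function fields and each $F_i/F_{i-1}$ is quadratic. The curve $E$ is defined over $F$ and has a point of order $3$. In Section~\ref{prelim} we show that, under a condition on the bad places of $E$, the rank goes up by exactly one at each quadratic step. For this we use the torsion point to compute $L$-functions modulo $3$, as Hall does in \cite{Hall}, and then apply Qiu's Gross--Zagier theorem \cite{Qiu}. In Section~\ref{proof} we arrange that the rank over $F$ is zero and that it does not change from $F_r$ to $K$. Here we use descent by a $3$-isogeny, removing Selmer classes with auxiliary places in the manner of \cite{MR}. The last step is to find a curve whose bad places are the prescribed ones together with two more, which we do by the circle method. Descent is combined with an additive theorem about primes in a similar way in \cite{KP,Zy1}.

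\subsection{The tower and the curves}\label{setup}
Throughout, $q$ is a power of $2$ and $\F_q$ is the full constant field of $K$. We write $\Tr_k$ for the trace from a finite field $k$ to $\F_2$, and $\Tr=\Tr_{\F_q}$. Fix $\lambda\in\F_q^\times$ with
\begin{equation}\label{lambda}
\Tr(\lambda)=\Tr(1/\lambda)=1.
\end{equation}
Such an element exists. Indeed, with $\psi=(-1)^{\Tr}$, Weil's bound for Kloosterman sums shows that the number of choices is
$$\frac14\sum_{x\ne0}(1-\psi(x))(1-\psi(1/x))\ge\frac{q+1-2\sqrt q}{4}>0.$$
Put $\lambda_i=\lambda$ for odd $i$ and $\lambda_i=1/\lambda$ for even $i$. Our tower consists of the fields $F_i=\F_q(t_i)$, where
\begin{equation}\label{tower}
t_{i-1}=\lambda_i\,(t_i+1/t_i)\qquad(1\le i\le r).
\end{equation}
The extension $F_i/F_{i-1}$ is separable and quadratic. The place $t_{i-1}=\infty$ splits into $t_i=\infty$ and $t_i=0$. The only ramified place is $t_{i-1}=0$, and $t_i=1$ lies above it. In particular $F_r/F$ is unramified outside $0$ and $\infty$. We write $t=t_0$, and identify the finite places of $F$ with the monic primes of $\F_q[t]$.

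Call a nonzero $u\in F$ \emph{admissible} if
\begin{itemize}
\item $u$ vanishes at $0$ and at $\infty$;
\item every pole of $u$ has order divisible by $3$;
\item every zero of $u(1+u)$ other than $0,\infty$ is inert in $F_r$, and its residue field contains $\F_4$.
\end{itemize}
For such $u$ we consider the curve
\begin{equation}\label{curve}
E=E_u:\quad y^2+xy+uy=x^3,\qquad \Delta=u^3(1+u),\qquad j=1/\Delta.
\end{equation}
The point $(0,0)$ has order $3$. Let $\phi\colon E\to E'$ be the isogeny whose kernel it generates. The dual isogeny $\hat\phi$ has kernel $\mu_3$.

\begin{lemma}\label{local}
Let $u$ be admissible, and let $k$ be the completion of a finite separable extension of $F$ at a place $w$.
\begin{enumerate}
\item If $w(u)>0$, then $E$ has split multiplicative reduction and $\phi E(k)=E'(k)$.
\item If $w(1+u)>0$, then $E$ has split multiplicative reduction and $\hat\phi E'(k)=E(k)$.
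\item Otherwise $E$ has good reduction.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1) the reduction has a node at $(0,0)$ with tangent cone $y(y+x)$. So $E$ is a Tate curve $\mathbb G_m/Q^{\Z}$, and $\ker\phi$ is generated by a rational point outside the identity component. Then $\phi$ is induced by the identity of $\mathbb G_m$, and is surjective on $k$-points.

In case (2) the node is at $(1,1)$, with tangent cone $X^2+XY+Y^2$, which splits over $\F_4$. Now $(0,0)$ has smooth reduction, so $\ker\phi=\mu_3\subset\mathbb G_m$ and it is $\hat\phi$ that is induced by the identity.

In case (3), if $u$ is integral then $\Delta$ is a unit. If not, write $u=b/a^3$ with $b$ a unit and $w(a)>0$. The model $y^2+axy+by=x^3$ has unit discriminant $b^3(a^3+b)$.
\end{proof}

We also recall the class field theory of $F$ (see \cite{Ha2}). For a monic polynomial $M$ and $\ell\ge0$ put
$$\cH(M,\ell)=(\F_q[t]/M)^\times\times\frac{1+t^{-1}\F_q[[t^{-1}]]}{1+t^{-\ell-1}\F_q[[t^{-1}]]}.$$
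A monic $P$ prime to $M$ has the class $(P,\,P/t^{\deg P})$ in this group. There is an abelian extension $H(M,\ell)$ of $F$, with constant field $\F_q$ and Galois group $\cH(M,\ell)$, in which the Frobenius of a prime is its class. The inertia group at $v\mid M$ is the $v$-component of $(\F_q[t]/M)^\times$. Every finite abelian extension of $F$ lies in some $H(M,\ell)\overline\F_q$. We write $\Gamma=\Gal(F^{\rm sep}/F)$ and $\Gamma_0=\Gal(F^{\rm sep}/F\overline\F_q)$, so that $\Gamma_0$ maps onto each $\cH(M,\ell)$.

\section{A preliminary rank formula}\label{prelim}

This section computes the growth of the rank in the tower. Admissible elements will be constructed in Section~\ref{proof}.

\begin{prop}\label{growth}
Let $u$ be admissible and $E=E_u$. For $1\le i\le r$ let $E_i$ be the twist of $E/F_{i-1}$ by the quadratic character of $F_i/F_{i-1}$. Then $E_i(F_{i-1})$ has rank $1$, and the Tate--Shafarevich group $\Sha(E_i/F_{i-1})$ is finite. Consequently
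$$\rank E(F_r)=\rank E(F)+r.$$
\end{prop}

We need two lemmas. The first is a variant of the construction of irreducible polynomials by iterating $x+1/x$, due to Wiedemann \cite{Wi} and Meyn \cite{Me}.

\begin{lemma}\label{inert}
For $0\le j<r$, the place $t_j=1$ of $F_j$ is inert in $F_r$. A prime $P=t^d+p_1t^{d-1}+\cdots$ other than $t$ is inert in $F_r$ if
\begin{equation}\label{star}
p_1=1\qquad\text{and}\qquad\Tr\bigl(\lambda P'(0)/P(0)\bigr)=1.
\end{equation}
\end{lemma}

\begin{proof}
Consider a place of $F_{i-1}$ at which $t_{i-1}$ takes a value $\beta\ne0,\infty$, with residue field $k$. It is inert in $F_i$ exactly when $X^2+(\beta/\lambda_i)X+1$ is irreducible over $k$, that is, when $\Tr_k(\lambda_i/\beta)=1$. In that case the two roots $\beta'$ and $1/\beta'$ both have trace $\beta/\lambda_i$ to $k$.

Now start from a place of $F_j$ with value $\beta\neq0,\infty$ and residue field $k$, and put $\mu=\lambda_{j+1}$. Suppose that $i\ge j+2$ and that the place is inert in $F_{i-1}$. Taking traces one step at a time, we find that it is inert in $F_i$ exactly when
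$$\Tr_k\Bigl(\frac{\lambda_i\beta}{\lambda_{j+1}\cdots\lambda_{i-1}}\Bigr)=1.$$
The coefficient of $\beta$ here is $\mu$ or $\mu^{-2}$, according as $i-j$ is odd or even. So the place is inert in $F_r$ as soon as
$$\Tr_k(\mu/\beta)=\Tr_k(\mu\beta)=\Tr_k(\mu^{-2}\beta)=1.$$
For $\beta=1$ this follows from (\ref{lambda}), since $\Tr(x^2)=\Tr(x)$. If $j=0$ and $\beta$ is a root of $P$, then $\beta$ and $1/\beta$ have traces $p_1$ and $P'(0)/P(0)$ to $\F_q$, and it follows from (\ref{lambda}) and (\ref{star}).
\end{proof}

\begin{lemma}[Qiu; Tate, Milne, Kato--Trihan]\label{bsd}
Let $A$ be a non-isotrivial elliptic curve over a global function field of any characteristic.
\begin{enumerate}
\item If $A$ has analytic rank $1$, then it has rank $1$ \cite[\S1.2]{Qiu}.
\item The following are equivalent: the rank of $A$ equals its analytic rank; $\Sha(A)$ is finite; $\Sha(A)[l^\infty]$ is finite for one prime $l$ \cite{KT}.
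\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{growth}]
Let $\chi$ be the character of $F_i/F_{i-1}$, with $\chi(w)=0$ at the ramified place. Put $T=q^{-s}$. Both fields are rational over $\F_q$, so they have the same zeta function, and $L(\chi,T)=1$.

Let $w$ be a place of $F_{i-1}$, of degree $d$. If $E$ has good reduction at $w$, then $\chi(w)=\pm1$, and the point of order $3$ shows that the trace of Frobenius satisfies $a_w\equiv1+q^d\pmod3$. The inverse of the Euler factor of $E_i$ is therefore
$$1-\chi(w)a_wT^d+q^dT^{2d}\equiv\bigl(1-\chi(w)T^d\bigr)\bigl(1-\chi(w)(qT)^d\bigr)\pmod3.$$
At a bad place it is $1-\chi(w)T^d$, by Lemma~\ref{local}. Multiplying over all places, we obtain
\begin{equation}\label{congruence}
L(E_i,T)\equiv L(\chi,T)L(\chi,qT)\prod_{w\ \rm bad}\bigl(1-\chi(w)(qT)^{\deg w}\bigr)\pmod3.
\end{equation}
The places of $F_{i-1}$ above the places $0,\infty$ of $F$ are $t_{i-1}=\infty$, $t_{i-1}=0$, and those above $t_j=1$ for $1\le j\le i-1$. The first splits in $F_i$, the second ramifies, and the rest are inert by Lemma~\ref{inert}. All other bad places are inert because $u$ is admissible. Thus $\Lambda(X)=L(E_i,X/q)$ satisfies
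$$\Lambda(X)\equiv(1-X)\prod_{w\ \rm bad,\ inert}(1+X^{\deg w})\pmod3,$$
and the right side has a simple zero at $X=1$.

Since $E_i$ is not isotrivial, $\Lambda$ is a polynomial over $\Z[1/2]$ with $\Lambda(0)=1$ and $\Lambda(X)=\pm X^{\deg\Lambda}\Lambda(1/X)$. Its roots in $\overline{\mathbb Q}_3$ are units, and exactly one of them, counted with multiplicity, reduces to $1$. By the functional equation this root is its own inverse, so it equals $1$. Hence $E_i$ has analytic rank $1$, and Lemma~\ref{bsd} applies. The last assertion follows from $\rank E(F_i)=\rank E(F_{i-1})+\rank E_i(F_{i-1})$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

By Proposition~\ref{growth}, we want to embed $F_r$ in $K$ and find admissible $u$ with
$$\rank E_u(F)=0\qquad\text{and}\qquad\rank E_u(K)=\rank E_u(F_r).$$
In Section~\ref{embed} we choose an embedding with large Galois group. In Section~\ref{aux} we choose places at which bad reduction will control the relevant Selmer groups. Section~\ref{circle} contains the additive result which supplies $u$, and Section~\ref{end} combines the three.

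\subsection{Embedding the tower}\label{embed}

\begin{lemma}\label{embedding}
There is $t_r\in K$ such that $n=[K:\F_q(t_r)]$ is a prime greater than $5$ and the following holds, with $F$ defined by (\ref{tower}). For some place $\fp$ of $F$ of degree greater than $1$, exactly one place of $K$ above $\fp$ is ramified, and it has ramification index $2$ and residue degree $1$.
\end{lemma}

\begin{proof}
Write $t=\Phi(t_r)$, where $\Phi$ is a rational function of degree $2^r$. Let $\gamma$ be the genus of $K$, let $m$ be large, and choose a prime $n\in(10m,20m]$. Choose places $x,Q,R$ of $K$ of degrees $m$, $3m$, $n-9m$. These degrees are distinct. Identify the completion at $x$ with $\F_{q^m}((\pi))$. At most $2^r(2q^{m/2}+1)$ elements of $\F_{q^m}$ are sent by $\Phi$ to $\infty$ or into a proper subfield, so there is $\theta\in\F_{q^m}$ with $\F_q(\Phi(\theta))=\F_{q^m}$. Let $\fp$ be the minimal polynomial of $\Phi(\theta)$.

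Since $\deg(2Q-3x)=3m>2\gamma-2$, the Riemann--Roch theorem gives $f\in K$ with polar divisor exactly $3Q+R$ and with $f\equiv\theta+\pi^2\pmod{\pi^3}$ at $x$. We take
$$t_r=f+h^2,\qquad h\in\mathcal L(Q-2x).$$
For every such $h$, the function $t_r$ has odd degree $n$, so it is separating. The place $x$ lies over $\fp$ with ramification index $2$ and residue degree $1$. Any other ramified place $y$ above $\fp$ has degree at least $m$ and is a zero of $dt_r=df$. There are at most $2n+2\gamma$ zeros of $df$, and they do not depend on $h$.

Fix such a zero $y\ne x,Q,R$ of degree at least $m$. The space $\mathcal L(Q-2x)$ has dimension at least $m+1-\gamma$, while $\mathcal L(Q-2x-y)$ has dimension at most $1$. So $h(y)$ is equidistributed over at least $q^{m-\gamma}$ values. At most $2^rm$ of these make $\Phi(f(y)+h(y)^2)$ a root of $\fp$. The proportion of $h$ which fail for some $y$ is thus at most $(2n+2\gamma)2^rmq^{\gamma-m}$, which is less than $1$ for large $m$.
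\end{proof}

Fix this embedding. Let $\Omega$ and $\Omega_r$ be the sets of $F$-embeddings of $K$ and $F_r$ in $F^{\rm sep}$. The fibres of $\Omega\to\Omega_r$ are $2^r$ \emph{blocks} of size $n$. Let $\widetilde K$ be the Galois closure of $K\F_4$ over $F$, and put $G=\Gal(\widetilde K/F)$.

An inertia group at $\fp$ is generated by a transposition inside one block. A transitive group of prime degree which contains a transposition is the full symmetric group. So the conjugates of this transposition generate a normal subgroup
$$\Pi=\Sym(n)^{2^r}\subset G,$$
which is the kernel of the action on $\Omega_r$ and $\F_4$. The quotient $G/\Pi$ is a $2$-group, and hence so is the abelianization of $G$.

Condition (\ref{star}) depends only on the class of $P$ in $\cH(t^2,1)$. By Lemma~\ref{inert} and the Chebotarev theorem, any $\sigma\in\Gamma$ whose image in that group satisfies (\ref{star}) acts on $\Omega_r$ as a single cycle. For $k=1,2$, say that an element of $G$ has \emph{type $k$} if it fixes $\F_4$, is a single cycle on $\Omega_r$, and has exactly $k$ cycles on $\Omega$. A place unramified in $\widetilde K$ has type $k$ if its Frobenius does. Both types occur: start from an element of $\Gamma_0$ satisfying (\ref{star}) and multiply by a permutation of one block, which changes the first return map on that block arbitrarily.

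Let $W$ be the kernel of $\F_3[\Omega]\to\F_3[\Omega_r]$. Since $3\nmid n$, there is an orthogonal decomposition
\begin{equation}\label{split}
\F_3[\Omega]\cong W\oplus\F_3[\Omega_r].
\end{equation}
For $V=\F_3$ or $W$ we put $V^*=\operatorname{Hom}(V,\mu_3)\cong V\otimes\mu_3$. By (\ref{split}), an element of type $k$ has a fixed space of dimension $k-1$ on both $W$ and $W^*$.

\begin{lemma}\label{detect}
Let $(V,k)$ be $(\F_3,1)$ or $(W,2)$. Every nonzero class in $H^1(F,V)$ or $H^1(F,V^*)$ has nonzero restriction at infinitely many places of type $k$.
\end{lemma}

\begin{proof}
Let $U$ be $V$ or $V^*$. As a $\Pi$-module, $W$ is the sum of the standard modules of the factors $\Sym(n)$. These are irreducible, pairwise non-isomorphic, and permuted transitively by $G$. So $U$ is irreducible. The standard module has no invariants, and it is a summand of $\F_3^n$, for which
$$H^1(\Sym(n),\F_3^n)=\operatorname{Hom}(\Sym(n-1),\F_3)=0.$$
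Also $\operatorname{Hom}(\Pi,\F_3)=0$. Hence $H^1(\Pi,U)=0$, and $H^1(G,U)=0$ because $[G:\Pi]$ is prime to $3$.

A cocycle $\xi$ with nonzero class therefore restricts to a nonzero equivariant homomorphism $\Gal(F^{\rm sep}/\widetilde K)\to U$, which must be onto. Let $\sigma\in\Gamma$ lift an element of type $k$, so that $(\sigma-1)U\ne U$. For $\tau$ fixing $\widetilde K$ we have $\xi(\tau\sigma)=\xi(\tau)+\xi(\sigma)$, and we can choose $\tau$ so that this lies outside $(\sigma-1)U$. Now apply the Chebotarev theorem to $\tau\sigma$.
\end{proof}

\subsection{Auxiliary places}\label{aux}
Let $S_1,S_2$ be disjoint finite sets of places of $F$. For $V=\F_3$ or $W$ define
\begin{align*}
\Sigma(V)&=\{\xi\in H^1(F,V):\ \xi\text{ is trivial at }S_1\text{ and unramified outside }S_2\},\\
\Sigma^*(V)&=\{\xi\in H^1(F,V^*):\ \xi\text{ is trivial at }S_2\text{ and unramified outside }S_1\}.
\end{align*}
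The two sets of local conditions are dual. If $\mathcal C_v\subset H^1(F_v,V)$ are the conditions defining $\Sigma(V)$, the Greenberg--Wiles formula \cite[(8.7.9)]{NSW} reads
\begin{equation}\label{wiles}
\dim\Sigma(V)-\dim\Sigma^*(V)=h^0(F,V)-h^0(F,V^*)+\sum_v\bigl(\dim\mathcal C_v-h^0(F_v,V)\bigr),
\end{equation}
where $h^i=\dim H^i$. Locally, $h^1(F_v,V)=h^0(F_v,V)+h^0(F_v,V^*)$. For $(V,k)$ as in Lemma~\ref{detect} and $v$ of type $k$, we thus have $h^0(F_v,V)=1$ and $h^1(F_v,V)=2$, and the unramified classes form a line. Adding such a place to $S_2$ raises (\ref{wiles}) by one, and adding it to $S_1$ lowers (\ref{wiles}) by one. At a place of type $1$ we have $H^1(F_v,W)=H^1(F_v,W^*)=0$, so adding it to either set does not change $\Sigma(W)$ or $\Sigma^*(W)$.

Put $\delta=1$ if $\F_4\subset\F_q$, and $\delta=0$ otherwise.

\begin{lemma}\label{sets}
There are disjoint finite sets $S_1\supset\{0,\infty\}$ and $S_2$, whose elements other than $0,\infty$ have type $1$ or $2$, such that
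$$\Sigma(W)=\Sigma^*(W)=0,\qquad\Sigma(\F_3)=0,\qquad\dim\Sigma^*(\F_3)=1-\delta.$$
\end{lemma}

\begin{proof}
Start with $S_1=\{0,\infty\}$, $S_2=\emptyset$ and $(V,k)=(W,2)$. If $\Sigma^*(V)$ contains a nonzero class, add to $S_2$ a new place of type $k$ at which that class is nontrivial. This makes $\Sigma^*(V)$ smaller, so we eventually reach $\Sigma^*(V)=0$. If now $\Sigma(V)$ contains a nonzero class, add to $S_1$ a new place of type $k$ at which it is nontrivial. This lowers $\dim\Sigma(V)$ by exactly one, so $\Sigma^*(V)$ remains zero by (\ref{wiles}). We repeat until both groups vanish.

Next do the same with $(V,k)=(\F_3,1)$, which does not affect the groups for $W$. Finally, if $\delta=0$, add one more place of type $1$ to $S_1$. Then $\Sigma(\F_3)$ is still zero, and $\Sigma^*(\F_3)$ is a line by (\ref{wiles}).
\end{proof}

\subsection{Two primes and a cube}\label{circle}
We write $\mathcal O_v$ for the completion of $\F_q[t]$ at $v$.

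\begin{prop}\label{additive}
Let $H=H(M,\ell)$, and let $N\supset H$ be a finite Galois extension of $F$ whose maximal abelian subextension lies in $H\overline\F_q$. Suppose that the constant field of $N$ is $\F_{q^c}$ with $3\nmid c$. For $j=1,2$ let $b_j$ be a monic divisor of $M$, and let $\sigma_j\in\Gamma_0$ have image $(h_j,h_{j,\infty})$ in $\cH(M,\ell)$. Suppose that for each $v\mid M$ the equation
\begin{equation}\label{localeq}
b_1y_1+b_2y_2=z^3
\end{equation}
has a solution in $\mathcal O_v$ with $y_j\equiv h_j\pmod{M\mathcal O_v}$. Then there are monic primes $P_1,P_2$, both of arbitrarily large degree, and a monic polynomial $a$, such that $P_j$ has Frobenius class $\sigma_j$ in $\Gal(N/F)$ and
$$b_1P_1+b_2P_2=a^3,\qquad\deg(b_1P_1)<\deg(a^3).$$
\end{prop}

We use the circle method over $\F_q[t]$, treating the primes as in Hayes \cite{Ha1}. Let $|\cdot|=q^{\deg}$ on $F_\infty=\F_q((1/t))$, give $\mathbb T=\{|\theta|<1\}$ measure $1$, and let $e(\theta)$ be the value of $\psi$ on the coefficient of $t^{-1}$ in $\theta$. Weyl differencing fails for cubes in characteristic $2$. In its place we use the case $\mathcal K=\{1,2,3\}$, $k=3$ of the Weyl-type estimate in \cite[\S3]{LLW}.

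\begin{lemma}[L\^e, Liu, Wooley]\label{weyl}
There are $c_0,C_0>0$, depending only on $q$, with the following property. Let $\epsilon>0$, let $L$ be large in terms of $\epsilon$ and $q$, and let $0<\eta\le c_0L$. If $f(x)=\theta x^3+\cdots$ is a polynomial over $F_\infty$ of degree at most $3$ and
$$\Bigl|\sum_{\deg x<L}e(f(x))\Bigr|\ge q^{L-\eta},$$
then there are $b,g\in\F_q[t]$ with $0<|g|\le q^{\epsilon L+C_0\eta}$ and $|g\theta-b|<q^{-3L+\epsilon L+C_0\eta}$.
\end{lemma}

Let $\mathcal P_j$ be the set of monic primes with Frobenius class $\sigma_j$ in $\Gal(N/F)$. In the rest of this subsection, implied constants may depend on all the data of Proposition~\ref{additive}.

\begin{lemma}\label{equi}
There are constants $\rho_j>0$ with the following property. Let $M\mid M'$, $\ell'\ge\ell$ and $c\mid d$. Every class of $\cH'=\cH(M',\ell')$ which lifts $(h_j,h_{j,\infty})$ contains
$$\frac1d\Bigl(\rho_j\frac{|\cH(M,\ell)|}{|\cH'|}\,q^d+O\bigl((1+\deg M'+\ell')q^{d/2}\bigr)\Bigr)$$
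primes of $\mathcal P_j$ of degree $d$.
\end{lemma}

\begin{proof}
Expand the two conditions on the prime in irreducible representations $\pi$ of $\Gal(N/F)$ and characters $\chi$ of $\cH'$. If $\pi\otimes\chi$ has no $\Gamma_0$-invariants, its $L$-function is a polynomial of degree $O(1+\deg M'+\ell')$, and Weil's Riemann hypothesis puts these pairs in the error term. Otherwise $\pi\otimes\chi$, being irreducible, factors through $\Gamma/\Gamma_0$. Then $\pi$ is one-dimensional, and the hypothesis on $N$ shows that $\chi$ factors through $\cH(M,\ell)$. So $\pi\chi$ is a character of $\Gal(\F_{q^c}/\F_q)$, and is trivial on primes of degree $d$. The main term thus has the stated form, with $\rho_j$ independent of $d$, of $\cH'$ and of the class. The Chebotarev theorem for $N/F$ gives $\rho_j>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{additive}]
Let $D=3L$ be large with $D\equiv\deg b_2\pmod c$, which is possible since $3\nmid c$. Put $d_2=D-\deg b_2$, and let $d_1$ be the largest multiple of $c$ which is less than $D-\deg b_1$. Define
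$$U_j(\theta)=d_j\sum_{\substack{P\in\mathcal P_j\\ \deg P=d_j}}e(\theta b_jP)\quad(j=1,2),\qquad U_3(\theta)=\sum_{\substack{a\ \rm monic\\ \deg a=L}}e(\theta a^3).$$
As the characteristic is $2$, the integral $\int_{\mathbb T}U_1U_2U_3$ is $d_1d_2$ times the number of solutions with these degrees. We show that it is $\gg q^{D+L}$.

Put $\kappa=\lfloor D/100\rfloor$. The major arcs are the disjoint balls $|\theta-b/g|<q^{\kappa-D}$, where $g$ is monic, $|b|<|g|\le q^\kappa$ and $(b,g)=1$. Apply Lemma~\ref{weyl} to $\theta(t^L+x)^3$, with $\epsilon$ and $\eta/L$ small constants. It gives $|U_3(\theta)|\le q^{(1-\eta_0)L}$ outside the major arcs, for a fixed $\eta_0>0$. By Cauchy--Schwarz and Parseval, $\int_{\mathbb T}|U_1U_2|\ll Dq^D$. So the minor arcs contribute $o(q^{D+L})$.

On a major arc write $\theta=b/g+\beta$. Then $e(\theta b_jP)$ depends only on the class of $P$ in $\cH(Mg,\kappa)$, and Lemma~\ref{equi} gives
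$$U_j(\theta)=\rho_jq^{d_j}s_j(b/g)I_j(\beta)+O(Dq^{D/2+2\kappa})\qquad(j=1,2).$$
Here $s_j(b/g)$ is the mean of $e(bb_jy/g)$ over the units $y$ modulo $Mg$ with $y\equiv h_j\pmod M$, and $I_j(\beta)$ is the mean of $e(\beta b_jy)$ over $y\in t^{d_j}h_{j,\infty}(1+t^{-\ell-1}\F_q[[t^{-1}]])$. Since $2\kappa\le L$, we have exactly
$$U_3(\theta)=q^Ls_3(b/g)I_3(\beta),$$
where $s_3(b/g)$ is the mean of $e(bz^3/g)$ over $z$ modulo $g$, and $I_3(\beta)$ is the mean of $e(\beta z^3)$ over $|z-t^L|<q^L$. The major arcs have measure $O(q^{3\kappa-D})$, so the error terms contribute $O(Dq^{D/2+L+5\kappa})=o(q^{D+L})$.

Cubing is an automorphism of the group of $1$-units of $F_\infty$. Hence $z^3$ is uniformly distributed on the ball $|w-t^D|<q^D$. This ball contains $b_1y_1+b_2y_2$ for all $y_1,y_2$ in the ranges defining $I_1,I_2$. So $I_1I_2I_3(\beta)$ is the mean of $e(\beta w)$ over $|w|<q^D$, which is $1$ if $|\beta|<q^{-D}$ and $0$ otherwise. We conclude that
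\begin{equation}\label{asymp}
\int_{\mathbb T}U_1U_2U_3=\rho_1\rho_2\,q^{d_1+d_2+L-D}\sum_{\deg g\le\kappa}B(g)+o(q^{D+L}),
\end{equation}
where $B(g)$ is the sum of $s_1s_2s_3(b/g)$ over the units $b$ modulo $g$.

The function $B$ is multiplicative. For $v\mid M$ we have $s_1(b/v^k)=0$ once $k$ is large. For $v\nmid M$, the means $s_1$ and $s_2$ are normalized Ramanujan sums. So $B(v^k)=0$ for $k\ge2$, and Weil's bound for $s_3$ gives
$$|B(v)|\le\frac{2}{|v|^{1/2}(|v|-1)}.$$
Thus $\sum_gB(g)$ converges absolutely to $\prod_v\sum_kB(v^k)$. For all large $k$, the factor at $v$ equals $|v|^k$ times the proportion of the allowed triples $(y_1,y_2,z)$ which satisfy (\ref{localeq}) modulo $v^k$. This is positive for $v\mid M$ by hypothesis. For $v\nmid M$ it is positive because of the solution $y_j=1/b_j$, $z=0$. Since $d_j=D+O(1)$, the right side of (\ref{asymp}) is $\gg q^{D+L}$.
\end{proof}

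\subsection{The curves and their ranks}\label{end}
Take $S_1,S_2$ from Lemma~\ref{sets}, and let $b_j$ be the product of the finite primes in $S_j$. Note that $t\mid b_1$ and $\fp\nmid b_1b_2$. If $\delta=0$, let $\xi\in F^\times$ represent a generator of $\Sigma^*(\F_3)\subset F^\times/F^{\times3}$.

\begin{lemma}\label{primes}
There are primes $P_1,P_2$ of type $1$ and of arbitrarily large degrees, and a polynomial $a$, such that $b_1P_1+b_2P_2=a^3$ and $\deg(b_1P_1)<\deg(a^3)$. If $\delta=0$, we may also require that $\xi$ is not a cube at $P_2$.
\end{lemma}

\begin{proof}
Let $N_0=\widetilde K$ if $\delta=1$, and $N_0=\widetilde K(\xi^{1/3})$ if $\delta=0$. In the second case, an element acting nontrivially on $\F_4$ acts on $\Gal(N_0/\widetilde K)$ by inversion. So in both cases $\Gal(N_0/F)$ has the same abelianization as $G$, and the maximal abelian subextension $N_0^{\rm ab}$ has $2$-power degree over $F$.

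Choose $\ell\ge1$ and a multiple $M$ of $t^2\fp b_1b_2$ such that $N_0^{\rm ab}\subset H\overline\F_q$, where $H=H(M,\ell)$. Put $N=N_0H$. Its maximal abelian subextension is $N_0^{\rm ab}H$. Its constant field has degree dividing $[N_0^{\rm ab}H:H]$, which is a power of $2$. So $N$ satisfies the hypotheses of Proposition~\ref{additive}.

Next we choose solutions of (\ref{localeq}) for $v\mid M$. Let $\mathcal U_v=1+v\mathcal O_v$, all of whose elements are cubes.
\begin{itemize}
\item If $v\mid b_1$, take any $y_1\in\mathcal U_v$ and $y_2\in b_2^{-1}\mathcal U_v$.
\item If $v\mid b_2$, take any $y_1\in b_1^{-1}\mathcal U_v$ and $y_2\in\mathcal U_v$.
\item If $v=\fp$, fix units $\zeta_1,\zeta_2$ with sum $1$, which exist since $\deg\fp>1$, and take any $y_j\in\zeta_jb_j^{-1}\mathcal U_v$.
\item For the other $v\mid M$, take $y_j=1/b_j$.
\end{itemize}
In each case $b_1y_1+b_2y_2$ is a cube in $\mathcal O_v$. These choices define $h_j\in(\F_q[t]/M)^\times$, and we put $h_{j,\infty}=1+t^{-1}$.

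Multiplying $y_j$ by $1+t$ at $v=t$ if necessary, we arrange that $(h_j,h_{j,\infty})$ satisfies (\ref{star}). The sign of the action on $\Omega$, restricted to $\Gamma_0$, is a character of $\cH(M,\ell)$. It is ramified at $\fp$, so it is nontrivial on $\mathcal U_\fp$, which has odd index in $\mathcal O_\fp^\times$. By the choice of $y_j$ at $\fp$, we arrange that its value on $(h_j,h_{j,\infty})$ is the sign of a single cycle on $\Omega$.

Let $\sigma_j\in\Gamma_0$ lift $(h_j,h_{j,\infty})$. If $\delta=0$, the field $F\F_4(\xi^{1/3})$ has Galois group $\Sym(3)$ over $F$, and after multiplying $\sigma_2$ by a commutator we may assume that it acts there as a $3$-cycle. Each $\sigma_j$ is a single cycle on $\Omega_r$, so multiplying it by a suitable permutation of one block makes it a single cycle on $\Omega$. This permutation is even, by our choice of sign. The alternating group of the block is perfect, so the permutation lifts to the second derived subgroup of $\Gamma$. Such a lift acts trivially on $H\overline\F_q$, and on $F\F_4(\xi^{1/3})$ when $\delta=0$. We may therefore assume that $\sigma_1$ and $\sigma_2$ have type $1$, and Proposition~\ref{additive} gives the result.
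\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $P_1,P_2,a$ from Lemma~\ref{primes}, with $P_1,P_2$ of large degree. They are distinct, since otherwise $P_1^2$ would divide the nonzero polynomial $b_1+b_2$. Hence $b_1P_1$, $b_2P_2$ and $a$ are pairwise coprime. Put
$$u=\frac{b_1P_1}{a^3},\qquad\text{so that}\qquad1+u=\frac{b_2P_2}{a^3}.$$
Then $u$ is admissible. Let $E=E_u$.

Add $P_2$ to $S_2$ and then $P_1$ to $S_1$, so that $S_1$ and $S_2$ become the sets of zeros of $u$ and of $1+u$. Both primes have type $1$, so we still have $\Sigma(W)=\Sigma^*(W)=0$. We follow the pair $(\dim\Sigma(\F_3),\dim\Sigma^*(\F_3))$ using (\ref{wiles}). If $\delta=1$, it goes from $(0,0)$ to $(1,0)$, and then to $(0,0)$ or $(1,1)$. If $\delta=0$, it goes from $(0,1)$ to $(0,0)$, because $\xi$ is not a cube at $P_2$, and then to $(0,1)$. In both cases
\begin{equation}\label{small}
\dim\Sigma(\F_3)+\dim\Sigma^*(\F_3)\le1+\delta.
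\end{equation}

\smallskip
\noindent\emph{The rank over $F$.} By Lemma~\ref{local}, $\Sel_\phi(E/F)\subset\Sigma(\F_3)$ and $\Sel_{\hat\phi}(E'/F)\subset\Sigma^*(\F_3)$. The kernels of $\phi$ and $\hat\phi$ on $F$-points have dimensions $1$ and $\delta$, so
$$\dim E'(F)/\phi E(F)+\dim E(F)/\hat\phi E'(F)=\rank E(F)+1+\delta.$$
Comparing with (\ref{small}), we see that $\rank E(F)=0$ and that both Selmer groups come from rational points. Hence $\Sha(E/F)[3]=0$.

\smallskip
\noindent\emph{The rank over $F_r$.} Proposition~\ref{growth} gives $\rank E(F_r)=r$. The group $\Sha(E/F_r)[3^\infty]$ is the direct sum of $\Sha(E/F)[3^\infty]$ and the groups $\Sha(E_i/F_{i-1})[3^\infty]$, so it is finite.

\smallskip
\noindent\emph{The rank over $K$.} Consider the idempotent $\varepsilon=1-n^{-1}\operatorname{res}\circ\operatorname{cor}$, where restriction and corestriction are taken for $K/F_r$. It acts compatibly on $E(K)\otimes\Z_3$, on $\Sha(E/K)[3^\infty]$ and on the Selmer groups of $\phi$, $\hat\phi$ and $3$. Shapiro's lemma and (\ref{split}) give
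$$\varepsilon H^1(K,\F_3)=H^1(F,W),\qquad\varepsilon H^1(K,\mu_3)=H^1(F,W^*).$$
A class which is trivial, or unramified, at all places of $K$ above $v$ corresponds to one which is trivial, or unramified, at $v$. So Lemma~\ref{local} shows that
$$\varepsilon\Sel_\phi(E/K)\subset\Sigma(W)=0,\qquad\varepsilon\Sel_{\hat\phi}(E'/K)\subset\Sigma^*(W)=0.$$
It follows that $\varepsilon\Sel_3(E/K)=0$, and hence that $\varepsilon$ kills $E(K)\otimes\Z_3$ and $\Sha(E/K)[3^\infty]$. Therefore $\rank E(K)=\rank E(F_r)=r$, and $\Sha(E/K)[3^\infty]\cong\Sha(E/F_r)[3^\infty]$ is finite. By Lemma~\ref{bsd}, the analytic rank of $E/K$ is also $r$.

Finally, $j(E)$ has a pole at $P_2$, whose degree is arbitrarily large. So we obtain infinitely many nonconstant $j$-invariants.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fg}]
Let $K'$ be the given field, choose $s\in K'$ transcendental over $\F_2$, and let $K$ be the algebraic closure of $\F_2(s)$ in $K'$. This is a global function field. Let $X$ be a normal projective variety over $\overline K$ with function field $K'\overline K$. If $E$ is an elliptic curve over $K$ with $E(K')\ne E(K)$, there is a nonconstant rational map from $X$ to $E$, so $E$ is a quotient of the Albanese variety of $X$. Such curves lie in finitely many isogeny classes over $\overline K$. The set of poles of $j$ is constant on each class, while the curves constructed above have infinitely many different sets of poles. So infinitely many of them, with distinct $j$-invariants, satisfy $E(K')=E(K)$.
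\end{proof}

We remark that the field $K$ enters the argument only through Lemma~\ref{embedding} and the choice of auxiliary places. The characteristic is used in that lemma, in the tower (\ref{tower}) and in the local solubility of (\ref{localeq}), and we make no claim here about other characteristics. The proof also does not write down the $r$ independent points, which come from the Heegner point construction behind Lemma~\ref{bsd}.

\end{document}
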